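\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=2.3cm]{geometry}
\usepackage[colorlinks]{hyperref}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\preccurlyeq}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fv}{\mathfrak{v}}
\newcommand{\fw}{\mathfrak{w}}
\newcommand{\sO}{\mathsf{O}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\norm}[1]{\left\|#1\right\|}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
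\newtheorem{definition}[theorem]{Definition}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks

\title[Spontaneous Generation of a Magnetic Field]{On the Spontaneous Generation of a Magnetic Field by Leray--Hopf Solutions of the Unforced 3D MHD Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider the incompressible MHD equations on $\R^3$, with arbitrary positive viscosity and resistivity and no external force. For a set of initial velocities which is dense in the energy space, we construct a continuum of Leray--Hopf solutions whose magnetic field is zero at time zero and nonzero at all small positive times. Hence a dynamo needs no seed field in the energy class, and Leray--Hopf solutions are not unique. The proof is not computer assisted. It rests on a slender vortex with an axial jet, which amplifies magnetic fluctuations much faster than axisymmetric perturbations of the velocity. A mean electromotive force passes the amplified field to a larger copy of the same vortex.
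\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
We consider the equations of incompressible magnetohydrodynamics for a velocity $u$ and a magnetic field $B$ on $\R^3$,
\begin{equation}\label{mhd}
\begin{cases}
\partial_t u+u\cdot\nabla u+\nabla \pi=\nu\Delta u+B\cdot\nabla B,\\
\partial_t B=\eta\Delta B+\curl(u\times B),\\
\dv u=\dv B=0,\qquad (u,B)|_{t=0}=(u_0,B_0),
\end{cases}
\end{equation}
where $\nu,\eta>0$. Every datum of finite energy has a global Leray--Hopf solution \cite{Leray,DL,ST}. The second equation is linear and homogeneous in $B$, so a smooth solution with $B_0=0$ has $B\equiv0$. We ask whether the same is true in the energy class:
\begin{center}
\emph{does $B_0=0$ imply $B\equiv0$ for Leray--Hopf solutions of \eqref{mhd}?}
\end{center}
This is the part of the uniqueness problem for \eqref{mhd} which has no counterpart for the Navier--Stokes equations. We prove that the answer is negative, for all $\nu,\eta>0$ and for a dense set of $u_0$. The precise statement is Theorem~\ref{thm:main}.

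Let us recall the closest results. Jia and \v Sver\'ak \cite{JS} showed that a suitable instability of a self-similar solution implies non-uniqueness of Leray--Hopf solutions of the Navier--Stokes equations; see \cite{GS} for numerical evidence. Albritton, Bru\'e and Colombo \cite{ABC} proved non-uniqueness with an external force, and their method was extended to forced MHD in \cite{WXZ}. Hou, Wang and Yang \cite{HWY} have presented a computer assisted proof for the unforced Navier--Stokes equations. It gives non-unique solutions of \eqref{mhd}, all with $B\equiv0$. The solutions obtained by convex integration \cite{BBV,LZZ}, or from critical data of infinite energy \cite{CP}, are not Leray--Hopf solutions. In the recent dynamo constructions \cite{CZSV,Rowan,DFLM,NFV} the velocity is prescribed. To our knowledge, Theorem~\ref{thm:main} is the first example of an unforced Leray--Hopf solution which creates a magnetic field. It also seems to be the first proof of non-uniqueness in this class for \eqref{mhd} which uses neither a force nor a computer.

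Our starting point is the analysis of a passive magnetic field in a thin layer by Butori, Flandoli and Luongo \cite{BFL}, see also \cite{FL}. They split the field into its mean and its fluctuation in the third variable, and they work with the vector potential. The mean then solves a triangular system, which cannot amplify it, and it is fed by the product of the fluctuations of $u$ and $B$. The fluctuation is damped through the Poincar\'e inequality. We use this structure without noise and in the opposite geometry, where the third direction is long. The damping then acts late, and the fluctuation has time to grow. Its product with a weak fluctuation of the velocity leaves a large mean vector potential, which survives.

The paper is organized as follows. Section~\ref{sec:physics} describes the physical picture. Section~\ref{sec:setting} contains the setting, the main result and the strategy of the proof. In Section~\ref{sec:apriori} we prove upper bounds for the perturbations of one vortex, and in Section~\ref{sec:emf} a lower bound for the mean electromotive force. Theorem~\ref{thm:main} is proved in Section~\ref{sec:proof}. Appendix~\ref{app} contains a spectral computation.

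\subsection{Comments on the physical motivation}\label{sec:physics}
Dynamo theory explains how a flow amplifies a seed field, and the seed is attributed to effects outside \eqref{mhd}, see \cite{Moffatt}. Suppose however that a flow contains dynamos at arbitrarily small scales, and that each of them seeds a larger one. The small dynamos are the fast ones, so infinitely many amplifications fit into any initial time interval. No seed is then needed.

The difficulty is that the flow cannot be prescribed. It has to decay freely, at large Reynolds number, and we need to know it throughout its life. We use the trailing vortex of Batchelor \cite{Batchelor}, that is, an Oseen vortex with a Gaussian axial jet. Its streamlines are helices, so it is a screw dynamo in the sense of \cite{Pono,Gilbert,RSS}; see \cite{NFV} for a rigorous treatment of steady smooth screw dynamos. The growing field has azimuthal number one. On the other hand, the Gaussian jet satisfies Rayleigh's stability criterion for axisymmetric perturbations \cite{BG}. We can therefore construct the flow in a symmetry class where it is stable, and find the magnetic instability in another one.

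\section{Functional Setting and Main Results}\label{sec:setting}
\subsection{Notation}
We write $x=(x_H,z)\in\R^2\times\R$, use cylindrical coordinates $(r,\theta,z)$, and set $x_H^\perp=re_\theta$ and $\langle x\rangle=(1+|x|^2)^{1/2}$. The $L^2$ norm is $\norm{\cdot}$, the Leray projection is $\PP$, and the subscript $\sigma$ denotes spaces of divergence free fields. The kernels of $e^{\eta t\Delta}$ on $\R^3$ and $\R^2$ are $K_t$ and $K^H_t$. The Dirac mass at the origin is $\delta_0$.

A vector field is \emph{axisymmetric} if its cylindrical components do not depend on $\theta$. A complex field is of \emph{type one} if it has the form $e^{i\theta}(A_re_r+A_\theta e_\theta+A_ze_z)$, with $A_r,A_\theta,A_z$ independent of $\theta$. Let $e_\pm=e_1\pm ie_2$. The integral of a field of type one is a multiple of $e_+$, and we define its \emph{moment} $\fm(A)$ by
\[
\int A\,dx=\fm(A)\,e_+,\qquad\text{that is,}\qquad \fm(A)=\tfrac12\,e_-\cdot\int A\,dx .
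\]
For $\ell\in[1,\infty]$, the space $Z_\ell$ has norm $\norm{A}_{Z_\ell}=\int e^{|x|/\ell}|A|\,dx$. We use the same norm for measures.

\subsection{Preliminaries}
Given a bounded field $u$, we denote by $S_u(t,t_0)$ the solution operator of
\begin{equation}\label{eqA}
\partial_tA=\eta\Delta A+u\times\curl A .
\end{equation}
Then $B=\curl A$ solves the second equation in \eqref{mhd}. If $u$ is axisymmetric, $S_u$ preserves fields of type one.

\begin{lemma}\label{lem:duhamel}
The following hold with constants depending only on $\eta$.
\begin{enumerate}[label=\roman*)]
\item If $(t-t_0)\norm{u}_{L^\infty}^2\le1$, then $|S_u(t,t_0)A|+\sqrt{t-t_0}\,|\curl S_u(t,t_0)A|\le CK_{2(t-t_0)}*|A|$.
\item Let $\ell^2\geq t_1-t_0$ and $\mathfrak k=\sup_{t'\in[t_0,t_1]}\int_{t'}^{t_1}\norm{u(t)}_{L^\infty}(t-t')^{-1/2}dt$. If $\mathfrak k\le c$, then
\[
\norm{S_u(t_1,t_0)A-K_{t_1-t_0}*A}_{Z_\ell}\le C\,\mathfrak k\norm{A}_{Z_\ell}.
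\]
\end{enumerate}
\end{lemma}
\begin{proof}
For i), iterate Duhamel's formula and use $|\nabla K_t|\le Ct^{-1/2}K_{2t}$. For ii), let
$I=\int_{t_0}^{t_1}\norm{u}_{L^\infty}\norm{\curl S_u(t,t_0)A}_{Z_\ell}dt$.
Duhamel's formula gives $I\le C\mathfrak k(\norm{A}_{Z_\ell}+I)$, and it bounds the difference in the statement by $CI$.
\end{proof}

We also use two standard smoothing properties. The first follows from the local theory of bounded mild solutions \cite[Section 4]{KNSS}, started at a time when $\norm{u}_{L^\infty}\le Cc\,h^{-1/2}$. The second is the energy estimate with time weights.

\begin{lemma}\label{lem:smoothing}
\begin{enumerate}[label=\roman*)]
\item A bounded mild solution of the Navier--Stokes equations on $[h/4,h]$ with $\norm{u}_{L^2L^\infty}\le c$ satisfies $\norm{\nabla^ju}_{L^\infty}\le Ch^{-(1+j)/2}$ on $[h/2,h]$, for $0\le j\le3$.
\item Let $h\le1$, let $u_1,u_2$ satisfy these bounds, and let $\partial_ty+\PP\dv(u_1\otimes y+y\otimes u_2+F)=\Delta y$ on $[h/2,h]$. Then
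$\norm{y(h)}_{H^3}\le Ch^{-3/2}(\norm{y(h/2)}+\norm{F}_{L^\infty H^3})$.
\end{enumerate}
\end{lemma}

\subsection{Description of the vortex}\label{sec:vortex}
By a change of the time unit we assume $\nu=1$. Set
\[
\sO(s,r)=\frac{4(1-e^{-r^2/4s})}{r^2}=\frac1s\int_0^1e^{-\xi r^2/4s}d\xi=\int_s^\infty\frac{e^{-r^2/4s'}}{s'^2}ds',\qquad \sG(s,r)=\frac{e^{-r^2/4s}}{s}.
\]
The fields $\sO x_H^\perp$ and $\sG e_z$ solve the heat equation, and $\sG=\frac12\dv(\sO x_H)$.

As in \cite{GW}, we use similarity variables. Let $Y$ be the space of fields of type one in $L^2(\R^2,e^{|\xi|^2/4\eta}d\xi;\C^2)$, and let $\cA=\eta\Delta+\frac12\xi\cdot\nabla+1$. This operator is self-adjoint on $Y$, with compact resolvent. Its eigenvalues are among $-j/2$, $j\ge0$, and the corresponding eigenfunctions are combinations of the derivatives of order $j$ of $K_1^H$. Its form norm controls $\norm{\nabla\beta}_Y$ and $\norm{|\xi|\beta}_Y$. Given $q,\Gamma>0$, define the bounded matrix potential
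\[
\cV_*\beta=-i\Gamma(\sO-q\sG)(1,|\xi|)\,\beta+\Gamma\,\frac{\partial_r\sO(1,|\xi|)}{|\xi|}\,(\xi\cdot\beta)\,\xi^\perp,\qquad\text{and set}\quad \gamma=\frac{\sqrt{\eta\Gamma}}2 .
\]
The next lemma is the dynamo property of the Batchelor vortex. It is proved in Appendix~\ref{app}.

\begin{lemma}\label{lem:spectral}
For every $n\ge1$ there are $q\in(0,\frac12)$ and $\Gamma\ge32\eta$ with $\gamma\ge n$, and $\gamma_*>(1-\frac1n)\gamma$, such that the solution of $\partial_\sigma\beta_*=(\cA+\cV_*)\beta_*$, $\beta_*(0)=e_+\delta_0$, satisfies $\norm{\beta_*(\sigma)}_Y\ge ce^{\gamma_*\sigma}$ for $\sigma\ge1$.
\end{lemma}

\begin{hypothesis}\label{hp}
The parameters are chosen in the following order.
\begin{itemize}
\item $a$ is a large absolute integer, $n=160a$, and $q,\Gamma$ are given by Lemma~\ref{lem:spectral}.
\item $\kappa_0>0$ is the constant of Lemma~\ref{lem:converter} below.
\item $\tau>0$ is small, and $\kappa_\tau=(\log\frac1\tau)^{-3/4}$, $\kappa=\kappa_0\kappa_\tau$.
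\end{itemize}
The remaining parameters are powers of $\tau$:
\begin{gather*}
R=T=\tau^{-\gamma/n}\ge\tau^{-1},\qquad \varrho=R^{-a},\qquad \cG=\tau^{-\gamma}=R^n=\varrho^{-160},\\
\eps=\varrho^2,\qquad L=\varrho^{-2},\qquad M=\varrho^{-6},\qquad t_*=\varrho^{12},\qquad \lambda=\varrho^{-50}.
\end{gather*}
\end{hypothesis}

Constants $c,C$ may depend on all fixed choices, but not on $\tau$. We write
\[
X\pl X'\quad\text{if}\quad X\le R^pX'\text{ for all small }\tau,\text{ with an \emph{absolute} exponent }p .
\]
In particular $p$ does not depend on $a$, $\eta$ or $\Gamma$. For instance $C\pl1$, $\tau^{-1}\pl1$ and $e^{C/\kappa}\pl1$. Only finitely many exponents $p$ occur, and $a$ is taken larger than all of them. Thus a quantity which is $\pl\varrho$ tends to zero with $\tau$. We write $O(\tau^\infty)$ for quantities smaller than every power of $\tau$.

From now on $s=t+\tau$. The vortex is
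\begin{gather*}
U=\Omega\,x_H^\perp+We_z,\\
\Omega=\Gamma\sum_{j=0}^n(-1)^j\binom nj\sO(s+j,r),\qquad W=-\frac{q\Gamma}{\kappa}\sum_{j=0}^n(-1)^j\binom nj\sG(s+j,r).
\end{gather*}
It solves the Navier--Stokes equations, because it solves the heat equation and $U\cdot\nabla U=-\Omega^2x_H$ is a gradient. The term $j=0$ is a Batchelor vortex with initial radius $\sqrt\tau$. The other terms are smooth uniformly in $\tau$, and they switch the vortex off after time one. Since $\Omega$ and $W$ are finite differences of order $n$ in $s$, the formulas for $\sO$ and $\sG$ give
\begin{gather}
|\nabla^j\Omega|+\kappa|\nabla^jW|\le C_j\,s^{-1-j/2}(1+s)^{-n}e^{-cr^2/(1+s)},\label{U1}\\
|\Omega|+r|\partial_r\Omega|\le \frac{C(1+s)^{-n}}{s+r^2},\qquad \frac{|\partial_r\Omega|}{r}\le\frac{\Gamma}{4s^2}+C.\label{U2}
\end{gather}

Fix $\chi_0\in C_c^\infty((-2,2);[0,1])$ equal to $1$ on $[-1,1]$. Let $\chi(z)=\chi_0(z/M)$, and let $\vartheta(t)$ be a standard cut-off equal to $1$ for $t\le T$ and to $0$ for $t\ge T+1$. The vortex of finite length is
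\begin{equation}\label{ubar}
\bar u=\vartheta\Big(\chi U+\frac{q}{2\kappa}\chi'\,\Omega\,x_H\Big).
\end{equation}
It is divergence free, since $W=-\frac q{2\kappa}\dv(\Omega x_H)$.

\subsection{Main Results}
\begin{definition}
A Leray--Hopf solution of \eqref{mhd} is a distributional solution $(u,B)\in C_w([0,\infty);L^2_\sigma)\cap L^2(0,\infty;\dot H^1)$ such that, for $t_0=0$ and for almost every $t_0>0$,
\begin{equation}\label{energy}
\norm{u(t)}^2+\norm{B(t)}^2+2\int_{t_0}^t\big(\nu\norm{\nabla u}^2+\eta\norm{\nabla B}^2\big)\le\norm{u(t_0)}^2+\norm{B(t_0)}^2\qquad\forall t\ge t_0 .
\end{equation}
\end{definition}

\begin{theorem}\label{thm:main}
Let $\nu,\eta>0$. There exist $\lambda>1$, $\alpha_0>0$ and an axisymmetric, divergence free Schwartz field $\mathfrak a$ with the following property. Let $\fw_0$ be any divergence free Schwartz field, let $j_0\in\mathbb N$, and set
\[
u_0(x)=\fw_0(x)+\sum_{j\ge j_0}\lambda^j\mathfrak a(\lambda^jx),\qquad B_0=0 .
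\]
Then there are $T_0>0$ and a continuum of Leray--Hopf solutions of \eqref{mhd} with this datum, pairwise distinct on $[0,T_0]$, such that
\[
B(t)\ne0\qquad\text{for every }t\in(0,T_0].
\]
They belong to $C([0,T_0];L^2)$ and are smooth on $(0,T_0]\times\R^3$. On this time interval they satisfy \eqref{energy} with equality, $\norm{u(t)}_{L^\infty}\le Ct^{-1/2}$ and $\norm{B(t)}_{L^3}\le Ct^{\alpha_0}$.
\end{theorem}

The same datum also has the solution $(u,0)$, where $u$ is any Leray--Hopf solution of the Navier--Stokes equations. The series in the theorem converges in $H^m$ for real $m\in[0,\frac12)$. Letting $j_0\to\infty$ we obtain:

\begin{corollary}
For every $m\in[0,\frac12)$, the initial velocities from which a Leray--Hopf solution instantly generates a magnetic field are dense in $H^m_\sigma(\R^3)$.
\end{corollary}

\begin{remark}
The range of $m$ is sharp. If $u_0\in H^{1/2}$ and $B_0=0$, weak-strong uniqueness forces $B=0$ for a short time. Our data are smooth away from the origin and bounded by $C/|x|$. We make no claim about smooth data.
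\end{remark}

\subsection{Strategy of the Proof}
The datum is a sequence of copies of one block, with ratio $\lambda$ between their sizes. A block consists of $\bar u$ and of a weak axisymmetric wave $\eps v$ with axial wave number $\kappa$. Each block sees the field left by the previous one as a point dipole $A=e_+\delta_0$.

During the time interval $[0,1]$ the vortex multiplies the component of this field with wave number $\kappa$ by almost $\cG$. This fluctuation dies at times of order $\kappa^{-2}$. Before it does, the electromotive force $\eps v\times B$ gives $A$ a moment of order $\eps\cG$ (Proposition~\ref{prop:alpha}). Diffusion then carries the moment to the next block, at the cost of a factor $\lambda^{-3}$. The gain per block is therefore about $\eps\cG\lambda^{-3}$.

To know the velocity we need $\eps$ and $\lambda^{-1}$ to be small compared with the inverse of its own amplification. The decisive fact is that, for axisymmetric perturbations, this amplification is a power of $\tau^{-1}$ which does not depend on $\Gamma$ (Proposition~\ref{prop:stab}). The exponent $\gamma$ in $\cG$ is instead as large as we wish. We also need an upper bound for the magnetic amplification with the sharp exponent $\gamma$ (Proposition~\ref{prop:upper}), so that errors are not amplified much more than the signal.

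This yields a discretely self-similar solution of the unforced Navier--Stokes equations with an unstable magnetic Floquet multiplier. We conclude with an unstable manifold argument, following the scheme of \cite{JS,ABC}. That step is qualitative, and it allows any non-axisymmetric instability of the velocity.

\section{A Priori Estimates}\label{sec:apriori}
We begin with the velocity. On a time interval $I$, let $\norm{w}_{\EE^m}=\norm{w}_{L^\infty(I;H^m)}+\norm{\nabla w}_{L^2(I;H^m)}$.

\begin{proposition}\label{prop:stab}
Let $2\le m\le10$, and let $w$ be an axisymmetric, divergence free solution of
\begin{equation}\label{lin}
\partial_tw=\cL w+\PP\dv F+\PP f,\qquad \cL w=\Delta w-\PP\dv(\bar u\otimes w+w\otimes\bar u),
\end{equation}
on an interval $I\subset[0,\infty)$ with left endpoint $t_0$. Then
\[
\norm{w}_{\EE^m}\pl\norm{w(t_0)}_{H^m}+\norm{F}_{L^2H^m}+\norm{f}_{L^1H^m}.
\]
The same holds on $\R^2\times(\R/2\pi\kappa^{-1}\mathbb Z)$, with $\chi\equiv1$ in \eqref{ubar}.
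\end{proposition}
\begin{proof}
\emph{Step 1: reductions.} Subtract the solution of the heat equation with the same datum and forces. The difference solves \eqref{lin} with zero datum and a force in $L^1H^m$. That force is $\pl$ the right-hand side of the claim, because $\bar u$ and its derivatives are $\pl1$ and vanish for $t\geq T+1$. By Duhamel's formula we may therefore assume $F=f=0$. By interpolation,
\begin{equation}\label{interp}
2\langle\cL y,y\rangle_{H^m}+\tfrac32\norm{\nabla y}_{H^m}^2\le R^{p_1}\mathbf 1_{\{t\le T+1\}}\norm{y}^2
\end{equation}
with $p_1$ absolute. Hence it suffices to bound $\norm{w(t)}$. For $t\ge1$ the energy estimate loses only the factor $\exp\int_1^\infty\norm{\nabla\bar u}_{L^\infty}\le e^{C/\kappa}\pl1$. It remains to prove $\norm{w(t)}\pl\norm{w(t_0)}_{H^2}$ for $t_0\le t\le1$.

\emph{Step 2: an energy adapted to the jet.} For $y$ real, axisymmetric and divergence free, let $y_P=y_re_r+y_ze_z$ and $\zeta=(\partial_zy_r-\partial_ry_z)/r$. Since $\zeta$ is an entry of $\nabla\curl y$, we have $\norm{\zeta}\le C\norm{y}_{H^2}$. With a large constant $\Lambda$, define
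\[
\cE(y)=\norm{y_P}^2+4s^2\norm{\zeta}^2+\Lambda\norm{y_\theta}^2+R^{-p_1}\norm{y}_{H^2}^2 .
\]
The first two terms form the Arnold functional \cite{Arnold} of the Gaussian jet. Let $\dot\cE(y)$ be the derivative of $\cE$ along $\partial_ty=\cL y$. We claim that
\begin{equation}\label{Edot}
\dot\cE(y)\le\Big(\frac2s+\frac C\kappa\Big)\cE(y)+\frac{C_1}{\sqrt s}\norm{\langle\partial_z\rangle^{1/2}y}^2-\cE(\partial_zy)-\tfrac12R^{-p_1}\norm{\nabla y}_{H^2}^2 .
\end{equation}
With $\bar\zeta=(\partial_z\bar u_r-\partial_r\bar u_z)/r$, the linearized equations give
\begin{align*}
\tfrac12\tfrac d{dt}\norm{y_P}^2+\norm{\nabla y_P}^2&=-\int(y_P\cdot\nabla\bar u_P)\cdot y_P+2\int\chi\Omega\,y_ry_\theta,\\
\tfrac12\tfrac d{dt}\norm{y_\theta}^2+\norm{\nabla y_\theta}^2+\norm{y_\theta/r}^2&=-\int y_\theta\Big(\chi(2\Omega+r\partial_r\Omega)y_r+\chi'r\Omega\,y_z+\frac{\bar u_r}ry_\theta\Big),\\
\tfrac12\tfrac d{dt}\norm{\zeta}^2+\norm{\nabla\zeta}^2&\le-\int\zeta\,y\cdot\nabla\bar\zeta-2\int\chi\Omega\,\frac{y_\theta}r\,\partial_z\zeta .
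\end{align*}
Every term containing a derivative of $\chi$ is $\pl M^{-1}\norm{y}_{H^2}^2$, hence at most $\cE(y)$. We disregard such terms. The summands of $W$ with $j\ge1$ contribute at most $C\kappa^{-1}\cE(y)$.

Let $W_0=-q\Gamma\sG(s,r)/\kappa$ be the remaining summand. Since $-\partial_rW_0/r=W_0/2s$, its contribution to $\frac12\dot\cE$ is
\begin{equation}\label{jet}
-\int\chi\,\partial_rW_0\,y_ry_z-2s\int\chi\,\frac{\partial_rW_0}r\,y_r(\partial_zy_r-\partial_ry_z).
\end{equation}
We integrate by parts, using $\partial_r(ry_r)=-r\partial_zy_z$ and $\partial_r(\partial_rW_0/r)=-\partial_rW_0/2s$. Up to terms with $\chi'$, the second integral equals $-\frac1{2s}\int\chi\,\partial_rW_0\,y_ry_z$. Thus the two terms in \eqref{jet} cancel.

We turn to the swirl. Since $|\Omega|\le C/s$, for $\Lambda$ large
\[
16s^2\Big|\int\chi\Omega\frac{y_\theta}r\partial_z\zeta\Big|\le4s^2\norm{\partial_z\zeta}^2+\Lambda\norm{y_\theta/r}^2 .
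\]
The other terms have the form $\int\chi\,\omega(r)\,y_ry_\theta$, with $\norm{\omega}_{L^2(\R^2)}\le Cs^{-1/2}$ by \eqref{U2}. Let $k$ be the Fourier variable of $z$. The divergence condition gives $\hat y_r=-\frac{ik}r\int_0^r\hat y_z\,r'dr'$, so $|\hat y_r|\le C|k|\norm{\hat y_z}_{L^2(\R^2)}$. These terms are therefore bounded by
\[
Cs^{-1/2}\norm{|\partial_z|^{1/2}y_z}\norm{|\partial_z|^{1/2}(\chi y_\theta)}\le C_1s^{-1/2}\norm{\langle\partial_z\rangle^{1/2}y}^2 .
\]
The derivative of the coefficient $4s^2$ contributes at most $\frac2s\cE(y)$. Together with \eqref{interp}, this proves \eqref{Edot}.

\emph{Step 3: a weight in the axial frequency.} At each frequency $k$, the swirl term in \eqref{Edot} exceeds the dissipation by a quantity with bounded time integral. To use this, let
\[
\varphi(s,k)=\exp\big(-C_1(1+C_1^2)\arctan(\sqrt s\,\langle k\rangle)\big).
\]
Then $c\le\varphi\le1$ and $|\partial_k\varphi|\le C$. Distinguishing whether $\sqrt s\langle k\rangle\le C_1$ or not, we find
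\[
2\partial_s\log\varphi+C_1s^{-1/2}\langle k\rangle-k^2\le1 .
\]
Let $y=\varphi(s,-i\partial_z)w$. Young's inequality in $k$ shows that the commutators of $\varphi$ with $\chi$ and its derivatives have norm at most $C/M$. Hence $\norm{[\varphi,\cL]w}_{H^2}\pl M^{-1}\norm{y}_{H^3}$, and this term is absorbed in \eqref{Edot}. Since $\cE$ is diagonal in $k$, we obtain $\frac d{dt}\cE(y)\le(2/s+C/\kappa)\cE(y)$. Therefore $\norm{w(t)}^2\le C\tau^{-2}e^{C/\kappa}\norm{w(t_0)}_{H^2}^2$.
\end{proof}

Next we bound the magnetic amplification. Let $g(t)=\min(t+\tau,1)^\gamma$, so that $g(T)/g(0)=\cG$. Let $\ell_0=R^{p_0}$, with $p_0$ a large absolute constant. We call an axisymmetric field $u$ \emph{admissible} on $[t_0,T]$ if
\[
u=\tilde\chi(z)U+u',\qquad 0\le\tilde\chi\le1,\qquad\norm{\tilde\chi'}_{L^\infty}+\norm{u'}_{L^\infty W^{1,\infty}}\le\ell_0^{-1}.
\]

\begin{proposition}\label{prop:upper}
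Let $u$ be admissible, $A$ of type one, $\ell\in[\ell_0,8\ell_0]$ and $0\le t_0<t\le T$. Then
\begin{equation}\label{upper}
\norm{S_u(t,t_0)A}_{Z_{2\ell}}+\sqrt{t-t_0}\,\norm{\curl S_u(t,t_0)A}_{Z_{2\ell}}\pl\frac{g(t)}{g(t_0)}\norm{A}_{Z_\ell}.
\end{equation}
If $\tilde u$ is also admissible, then
\begin{equation}\label{diff}
\norm{S_u(T,t_0)A-S_{\tilde u}(T,t_0)A}_{L^1}\pl\cG\,\norm{\langle x\rangle^{-1}(u-\tilde u)}_{L^\infty}\norm{A}_{Z_1}.
\end{equation}
\end{proposition}
\begin{proof}
Let $B=e^{\langle x\rangle/\ell}\curl S_u(t,t_0)A$. It is of type one and solves
\[
\partial_tB=\eta\Delta B-\tilde\chi(i\Omega+W\partial_z)B+\tilde\chi\,e^{i\theta}B_r\,(r\partial_r\Omega\,e_\theta+\partial_rW\,e_z)+E,
\]
where $\norm{E}\pl\ell_0^{-1}\norm{B}_{H^1}$, with an exponent independent of $p_0$. We first prove
\begin{equation}\label{L2B}
\norm{B(t)}\pl\frac{g(t)}{g(t')}\norm{B(t')},\qquad t_0<t'\le t\le T .
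\end{equation}
On $[1,T]$ this follows from the energy estimate, because $\int_1^\infty\norm{\nabla U}_{L^\infty}\le C/\kappa$.

For $t\le1$ set
\[
\Theta=\frac\Gamma{4s^2},\quad d=\sqrt{\frac{\Theta}{2\eta}}\ge1,\quad\varpi^2=\max\big(1,d\min(r,1)^2\big),\quad X_1=\varpi B_r,\quad X_2=B_\theta/\varpi .
\]
With $\Delta_0=\partial_r^2+r^{-1}\partial_r+\partial_z^2$, we have
\[
(\Delta B)_r=\Big(\Delta_0-\frac2{r^2}\Big)B_r-\frac{2i}{r^2}B_\theta,\qquad(\Delta B)_\theta=\Big(\Delta_0-\frac2{r^2}\Big)B_\theta+\frac{2i}{r^2}B_r .
\]
Moreover $|\partial_t\log\varpi|\le1/2s$. Leaving aside the terms with $E$ and $\tilde\chi'$, we get for $X=(X_1,X_2)$
\begin{gather*}
\tfrac12\tfrac d{dt}\norm{X}^2\le\frac{\norm{X}^2}{2s}+\int Q\,dx,\\
Q=-\eta\Big(\frac2{r^2}-\frac{|\partial_r\varpi|^2}{\varpi^2}\Big)|X|^2+\operatorname{Re}\Big[X_1\overline{X_2}\Big(\frac{2i\eta(\varpi^2+\varpi^{-2})}{r^2}+\frac{\tilde\chi\,r\partial_r\Omega}{\varpi^2}\Big)\Big].
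\end{gather*}
By \eqref{U2}, $r|\partial_r\Omega|/\varpi^2\le\Theta/d+C$ everywhere. Where $dr^2\le1$ we have $\varpi=1$, and the terms with $\eta$ add up to $-2\eta r^{-2}|X_1+iX_2|^2\le0$. Elsewhere the first term of $Q$ is at most $-\eta r^{-2}|X|^2$. It absorbs the term with $2i\eta\varpi^{-2}r^{-2}$, and $\varpi^2/r^2\le d$. In both cases
\[
Q\le\Big(\sqrt{4\eta^2d^2+\Theta^2/d^2}+C\Big)|X_1||X_2|\le\Big(\frac\gamma s+C\Big)|X|^2 .
\]
Stretching involves only $B_r$. So, leaving aside the same terms,
\[
\tfrac12\tfrac d{dt}\norm{B}^2+\eta\norm{\nabla B}^2\le R^{p_2}\norm{X_1}\norm{B}
\]
with $p_2$ absolute. Consider $\mathcal N=\norm{X}^2+R^{-2p_2}\norm{B}^2$. For $p_0$ large, the terms left aside are absorbed by $\mathcal N$ and by $\eta R^{-2p_2}\norm{\nabla B}^2$. Hence $\mathcal N'\le((2\gamma+1)/s+C)\mathcal N$. Since $\mathcal N\pl\norm{B}^2\pl\mathcal N$, we obtain \eqref{L2B}.

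Since $\norm{u}_{L^\infty}\pl1$, Lemma~\ref{lem:duhamel} i) gives \eqref{upper} up to a time $t'=t_0+R^{-p}$, together with $\norm{B(t')}\pl\norm{A}_{Z_\ell}$. After $t'$, the bound on the curl follows from \eqref{L2B} and the Cauchy--Schwarz inequality. The bound on the potential then follows from Duhamel's formula for \eqref{eqA}. Finally
\begin{equation}\label{duh}
S_u(T,t_0)A-S_{\tilde u}(T,t_0)A=\int_{t_0}^TS_{\tilde u}(T,t)\big[(u-\tilde u)\times\curl S_u(t,t_0)A\big]dt ,
\end{equation}
and \eqref{diff} follows by applying \eqref{upper} with $\ell=\ell_0$ and $\ell=4\ell_0$.
\end{proof}

The vortex alone does not amplify the mean field by anything comparable to $\cG$. This is the triangular structure used in \cite{BFL}, which goes back to \cite{Zel}. We write $\overline A=\int_\R A\,dz$.

\begin{lemma}\label{lem:mean}
Let $A\in L^1$ be of type one. Then $|\fm(S_U(T,t)A)|\pl\norm{\overline A}_{L^1(\R^2)}$ for $0\le t\le T$. Moreover, uniformly for $t\ge t_1:=\kappa^{-1/4}$,
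\[
\fm(S_U(T,t)A)=\fm(A)+o(1)\norm{\overline A}_{L^1(\R^2)}\qquad\text{as }\tau\to0 .
\]
\end{lemma}
\begin{proof}
Since $U$ is independent of $z$, the integral in $z$ of a solution solves \eqref{eqA}, and Lemma~\ref{lem:duhamel} applies to it on $\R^2$. With $\overline B=\curl\overline A$ we have $\overline B_H=-\nabla^\perp\overline A_z$ and
\[
(\partial_t+\Omega\partial_\theta-\eta\Delta)\overline A_z=0,\qquad(\partial_t+\Omega\partial_\theta-\eta\Delta)\overline B_z=\overline B_H\cdot\nabla W .
\]
Normalize the datum in $L^1(\R^2)$. By Lemma~\ref{lem:duhamel} i), after a time $R^{-p}$ the moment and the $L^2$ norms of $\overline A,\overline B$ are $\pl1$. From then on, the two energy estimates give first $\norm{\overline B_H}_{L^2L^2}\pl1$ and then $\norm{\overline B_z}_{L^\infty L^2}\pl1$. The first claim follows from $\frac d{dt}\int\overline A=\int U\times\overline B$. The second follows from Lemma~\ref{lem:duhamel} ii) with $\ell=\infty$, because $\mathfrak k\le C\kappa^{-1}t_1^{-n}\to0$ on $[t_1,T]$.
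\end{proof}

\section{The Mean Electromotive Force}\label{sec:emf}
Let $B^0(t)=\curl S_U(t,0)e_+\delta_0$ be the field produced by the vortex from a dipole. Its Fourier mode with axial wave number $\kappa$ is
\begin{equation}\label{mode}
\int_\R e^{-i\kappa z}B^0\,dz=\kappa\,e^{-\eta\kappa^2t}\Big(b,\ \frac i\kappa\dv b\Big),
\end{equation}
where $b(t):\R^2\to\C^2$ is of type one and solves
\begin{equation}\label{eqb}
\partial_tb=\eta\Delta b+\cV b,\qquad\cV b=-i(\Omega+\kappa W)b+\frac{\partial_r\Omega}r(x_H\cdot b)\,x_H^\perp,\qquad b(0)=e_+\delta_0 .
\end{equation}
Note that $b$ does not depend on $\kappa$. By \eqref{U1} and \eqref{U2}, $|\cV|\le Cs^{-1}(1+s)^{-n}$. Duhamel's formula then gives
\begin{equation}\label{gauss}
|b|+\sqrt t\,|\nabla b|\le\tau^{-C}K^H_{2t},\qquad 0<t\le T .
\end{equation}
We first describe $b$ long after the vortex has died.

\begin{lemma}\label{lem:late}
Along a sequence $\tau\to0$ there are numbers $\fn\ge\cG/R^2$ such that the fields
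\[
b^\tau(t,x)=\fn^{-1}\kappa_\tau^{-2}\,b(t/\kappa_\tau^2,x/\kappa_\tau)
\]
satisfy
\begin{equation}\label{dom}
\big\|e^{c|x|^2/t}(|b^\tau|+|\nabla b^\tau|)\big\|\le C(t+t^{-1})^C,\qquad t\ge\kappa_\tau^2 .
\end{equation}
For each $t>0$ they converge weakly in $H^1$ to $b_\infty(t)=\fp(\nabla)K_t^H$, where $\fp$ is a nonzero $\C^2$-valued polynomial.
\end{lemma}
\begin{proof}
Write $b=s^{-1}\beta(\sigma,x_H/\sqrt s)$ with $\sigma=\log s$. Then $\partial_\sigma\beta=(\cA+\tilde\cV(\sigma))\beta$, where
\[
|\tilde\cV-\cV_*|\le Ce^\sigma\quad(\sigma\le0),\qquad|\tilde\cV|\le Ce^{-\sigma}\quad(\sigma\ge0).
\]
The semigroup generated by $\cA+\cV_*$ is compact. Choose $\gamma'\in((1-\frac1n)\gamma,\gamma_*)$ which is not the real part of an eigenvalue. Let $P_\pm$ be the spectral projections on the two sides of $\gamma'$. In an equivalent norm, the time one map multiplies norms by at least $e^{\gamma'+c}$ on $P_+Y$, and by at most $e^{\gamma'-c}$ on $P_-Y$.

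By Lemma~\ref{lem:spectral}, $P_+\beta_*(1)\ne0$. Also $\beta(\log\tau+1)\to\beta_*(1)$ in $Y$ as $\tau\to0$. So $\beta(\log\tau+1)$ lies in a fixed cone $\{\norm{P_-\beta}\le C\norm{P_+\beta}\}$. While $e^\sigma$ is below a small constant, the time one maps of $\cA+\tilde\cV$ preserve this cone and multiply $\norm{P_+\beta}$ by at least $e^{\gamma'}$. Hence there is $\sigma_1\in[-C,0]$ such that
\[
\norm{\beta(\sigma_1)}_Y\ge c\tau^{-\gamma'},\qquad\norm{\beta(\sigma_1-1)}_Y\le C\norm{\beta(\sigma_1)}_Y .
\]

By smoothing, the Dirichlet quotient $\mathcal Q=-\langle\cA\beta,\beta\rangle_Y/\norm{\beta}_Y^2$ is at most $C$ at $\sigma_1$. As in \cite{BT},
\[
\mathcal Q'=\frac{-2\norm{(\cA+\mathcal Q)\beta}_Y^2-2\operatorname{Re}\langle\tilde\cV\beta,(\cA+\mathcal Q)\beta\rangle_Y}{\norm{\beta}_Y^2}\le\tfrac12\|\tilde\cV\|_{L^\infty}^2 .
\]
Therefore $\mathcal Q\le C$ and $|\frac d{d\sigma}\log\norm{\beta}_Y|\le C$ for all $\sigma\ge\sigma_1$. Let $\sigma_\tau=\log\kappa_\tau^{-2}$ and $\fn=\norm{\beta(\sigma_\tau)}_Y$. Then $\fn\ge c\kappa_\tau^C\tau^{-\gamma'}\ge\cG/R^2$, and \eqref{dom} holds.

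The functions $\fn^{-1}\beta(\sigma_\tau+\cdot)$ are precompact in $C_{\rm loc}(\R;Y)$. A limit solves $\partial_\sigma\beta=\cA\beta$ on $\R$, has norm one at $\sigma=0$, and has norm at most $e^{C|\sigma|}$. It is thus a nonzero finite combination of eigenmodes of $\cA$. In the original variables it is $\fp(\nabla)K_t^H$.
\end{proof}

From now on $\tau$ belongs to this sequence. We choose a velocity wave which is correlated with $b_\infty$.

\begin{lemma}\label{lem:converter}
There are $\kappa_0>0$ and an axisymmetric $\fv\in C_c^\infty(\R^2\setminus\{0\};\C^3)$ such that $e^{-i\kappa_0z}\fv$ is divergence free and
\[
\mathcal I:=\frac12\,e_-\cdot\int_0^\infty\!\!\int_{\R^2}e^{t(\Delta-\kappa_0^2)}\fv\times e^{-\eta\kappa_0^2t}\Big(b_\infty,\frac i{\kappa_0}\dv b_\infty\Big)dx\,dt\ne0 .
\]
\end{lemma}
\begin{proof}
Choose $\kappa_0$ such that $\kappa_0^2-\Delta$ does not divide $\fp(\nabla)$. This excludes finitely many values. Let
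\[
H_H=\fp(\nabla)(\kappa_0^2-\Delta)^{-1}\delta_0,\qquad H=(H_H,i\kappa_0^{-1}\dv H_H).
\]
The field $H$ is of type one, is smooth away from the origin, and decays exponentially. By the choice of $\kappa_0$, it is not supported at the origin. Since $e_-=e^{-i\theta}(e_r-ie_\theta)$,
\[
2(1+\eta)\,\mathcal I=e_-\cdot\int\fv\times H=\int\big(\fv_\theta H_z+i\fv_rH_z-\fv_z(H_\theta+iH_r)\big)dx .
\]
Suppose that this vanishes for every allowed $\fv$. The component $\fv_\theta$ is arbitrary, so $H_z=0$ for $r>0$. The component $\fv_z$ is subject only to $\int\fv_z\,dx=0$. So $H_\theta+iH_r$ is constant for $r>0$, hence zero. Now $\dv H_H=0$ reads $\partial_r(rH_r)+H_r=0$, and $H_r$ is a multiple of $r^{-2}$. By the exponential decay, $H=0$ for $r>0$. This is a contradiction.
\end{proof}

Let $v^c=e^{-i\kappa z}\hat v(t,x_H)$ solve \eqref{lin} with $\chi\equiv1$, $F=f=0$ and $\hat v(0)=\fv(\kappa_\tau\cdot)$. By Proposition~\ref{prop:stab},
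\begin{equation}\label{vbound}
\sup_{t\geq0}\norm{\hat v(t)}_{H^{10}}\pl1,\qquad\sup_{t\ge T}\norm{\hat v(t)}_{H^9}=O(\tau^\infty).
\end{equation}
The second bound uses the factor $e^{-\kappa^2t}$ which the Poincar\'e inequality in $z$ adds to the energy estimate, and interpolation. For a bounded axisymmetric field $v$, define
\[
\alpha(v)=\int_0^T\fm\big(S_U(T,t)[v\times B^0(t)]\big)dt .
\]
This is the moment created, to first order, by the mean electromotive force of $v$.

\begin{proposition}\label{prop:alpha}
For $\tau$ small, one of the fields $v=\operatorname{Re}v^c$, $v=\operatorname{Im}v^c$ satisfies $|\alpha(v)|\ge\cG/R^3$.
\end{proposition}
\begin{proof}
By linearity it suffices to show that $\alpha(v^c)=\kappa\kappa_\tau^{-2}\fn\,(\mathcal I+o(1))$. By \eqref{mode},
\[
\overline{v^c\times B^0}=\kappa\,e^{-\eta\kappa^2t}\,\hat v\times(b,i\kappa^{-1}\dv b)=:\mathsf E(t).
\]
Write $\hat v=v^\flat+v'$, with $v^\flat=e^{t(\Delta-\kappa^2)}\hat v(0)$. The datum $\hat v(0)$ is supported in $\{r\ge c/\kappa\}$. The Gaussian bounds for $v^\flat$ and \eqref{U1} therefore give
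\[
\|U\otimes v^\flat\|_{H^3}\le\tau^{-C}e^{-c/(\kappa^2(1+t))}\quad(t\ge0),\qquad\|U\otimes v^\flat\|\le C\kappa^{-1}t^{-n}e^{-c/(\kappa^2t)}\quad(t\ge1).
\]

\emph{Early times.} For $t\le t_1=\kappa^{-1/4}$ the exponential is $O(\tau^\infty)$, because $\kappa^{-7/4}=c(\log\frac1\tau)^{21/16}$. Proposition~\ref{prop:stab} gives $\norm{v'}_{H^3}=O(\tau^\infty)$ on $[0,t_1]$. Moreover $\int|v^\flat|K_{2t}^H\le Ce^{-c/(\kappa^2t)}$. By \eqref{gauss}, $\int_0^{t_1}\norm{\mathsf E}_{L^1}dt=O(\tau^\infty)$. By Lemma~\ref{lem:mean}, these times contribute $O(\tau^\infty)$ to $\alpha(v^c)$.

\emph{Late times.} Since $\int_{t_1}^\infty\norm{\nabla U}_{L^\infty}\le1$, the energy estimate gives
\[
\norm{v'(t)}\le C\kappa^{2n-2}e^{-c/(\kappa^2t)}+O(\tau^\infty),\qquad t_1\le t\le T .
\]
We pass to the variables $(\kappa_\tau^2t,\kappa_\tau x_H)$, which produces the factor $\kappa\kappa_\tau^{-2}\fn$ in $\int\!\!\int\mathsf E$. By \eqref{dom} and the last bound, the part with $v'$ is $o(1)$ times this factor, in $L^1$ of space-time.

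In the new variables $v^\flat$ equals $e^{t(\Delta-\kappa_0^2)}\fv$. By \eqref{dom}, the spatial $L^1$ norm of the part with $v^\flat$ is at most $C(t+t^{-1})^Ce^{-c(t+t^{-1})}$. Lemma~\ref{lem:late} and dominated convergence give
\[
\int_{t_1}^T\fm(\mathsf E)\,dt=\kappa\kappa_\tau^{-2}\fn\,(\mathcal I+o(1)),\qquad\int_{t_1}^T\norm{\mathsf E}_{L^1}dt\le C\kappa\kappa_\tau^{-2}\fn .
\]
The second part of Lemma~\ref{lem:mean} concludes the proof.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}
Let $v$ be the real field of Proposition~\ref{prop:alpha}. We use the product estimates on $\R^3$, for $m\geq2$,
\begin{equation}\label{prod}
\norm{u'\otimes w}_{L^2H^m}\le C\norm{u'}_{L^2W^{m,\infty}}\norm{w}_{\EE^m},\qquad\norm{w\otimes w'}_{L^2H^m}\le C\norm{w}_{\EE^m}\norm{w'}_{\EE^m}.
\end{equation}
Their constants do not depend on the time interval, because $\norm{w}_{L^\infty}\le C\norm{\nabla w}_{H^1}$. The first step is to turn $U+\eps v$ into an exact solution of finite energy.

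\begin{lemma}\label{lem:block}
There is a smooth global axisymmetric solution $\fu$ of the unforced Navier--Stokes equations, with Schwartz datum, such that
\begin{gather}
\norm{\fu}_{L^\infty W^{3,\infty}}\pl1,\qquad\norm{\fu}_{L^\infty H^5}\pl\varrho^{-3},\qquad\norm{\fu-\bar u}_{(L^2\cap L^\infty)(0,\infty;W^{3,\infty})}\pl\eps,\label{block1}\\
\norm{\langle x\rangle^{-1}(\fu-U-\eps v)}_{L^\infty([0,T]\times\R^3)}+\norm{\fu}_{(L^2\cap L^\infty)(T,\infty;L^\infty)}\pl\varrho^3 .\label{block2}
\end{gather}
\end{lemma}
\begin{proof}
Let $h(z)=\chi_0(z/L)$ and $v^L=\vartheta\curl(h(-\Delta)^{-1}\curl v)$. The inverse Laplacian costs at most $\kappa^{-2}$, because $v$ has axial wave numbers $\pm\kappa$. Note that $\chi=1$ on the support of $h$.

Insert $\bar u+\eps v^L$ in the Navier--Stokes equations. As pressure take $-\vartheta^2\chi^2\int_r^\infty\Omega^2r'dr'$ plus $\eps\vartheta h$ times the pressure of $v$. The residual is supported in $t\le T+1$. By \eqref{U1} and \eqref{vbound}, its terms have the following size in $L^1H^5$:
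\begin{itemize}
\item those with a derivative of $\chi$ are $\pl M^{-1/2}=\varrho^3$;
\item those linear in $\eps$ with a derivative of $h$ are $\pl\eps L^{-1/2}=\varrho^3$;
\item the term quadratic in $\eps$ is $\pl\eps^2L^{1/2}=\varrho^3$;
\item those due to the cut-off $\vartheta$ are $\pl M^{1/2}T^{-n}+O(\tau^\infty)\leq\varrho^3$.
\end{itemize}
By Proposition~\ref{prop:stab}, \eqref{prod} and the contraction principle, there is a solution $\fu=\bar u+\eps v^L+w_1$ with $w_1(0)=0$ and $\norm{w_1}_{\EE^5}\pl\varrho^3$ on $[0,\infty)$. The bounds follow, using $|1-\chi|\le|z|/M$ and $|1-h|\le|z|/L$.
\end{proof}

Next we superpose all scales. Let
\[
J=[t_*,\lambda^2t_*],\quad\fu_k(t,x)=\lambda^{-k}\fu(\lambda^{-2k}t,\lambda^{-k}x),\quad\cU=\sum_{k\ge0}\fu_k,\quad F=\sum_{j\ne k}\fu_j\otimes\fu_k,\quad\mathcal Dw=\lambda w(\lambda\,\cdot).
\]
During $J$ the block $\fu_0=\fu$ is active, and the blocks with $k\ge1$ have hardly evolved. The remains of the smaller blocks are contained in a perturbation $w$. The field $\cU+w$ solves the Navier--Stokes equations if
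\begin{equation}\label{eqw}
\partial_tw+\PP\dv(\cU\otimes w+w\otimes\cU+w\otimes w+F)=\Delta w .
\end{equation}
Since $\mathcal D\,\cU(\lambda^2t)=\cU(t)+\mathcal D\fu(\lambda^2t)$, the passage from one scale to the next is the map
\[
\Phi:\ w(t_*)\longmapsto\mathcal D(w+\fu)(\lambda^2t_*).
\]

\begin{lemma}\label{lem:dss}
$\Phi$ has an axisymmetric fixed point $w_*\in H^3_\sigma$. The corresponding solution $u_*=\cU+w$ on $J$ is admissible on $[t_*,T]$, and
\begin{equation}\label{ustar}
\norm{\langle x\rangle^{-1}(u_*-U-\eps v)}_{L^\infty([t_*,T]\times\R^3)}+\norm{u_*}_{(L^2\cap L^\infty)(T,\lambda^2t_*;L^\infty)}\pl\varrho^3 .
\end{equation}
\end{lemma}
\begin{proof}
By \eqref{block1}, at all times $\norm{\fu_k}_{W^{3,\infty}}\pl\lambda^{-k}$ and $\norm{\fu_k}_{H^3}\pl\lambda^{k/2}\varrho^{-3}$. Hence $\norm{F}_{L^\infty H^3}\pl\lambda^{-1}\varrho^{-3}$. Since $|J|^{1/2}\le\lambda\varrho^6$,
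\[
\norm{F}_{L^2(J;H^3)}\pl\varrho^3,\qquad\norm{\cU-\fu}_{(L^2\cap L^\infty)(J;W^{3,\infty})}\pl\varrho^6 .
\]
Consider axisymmetric data with $\norm{w(t_*)}_{H^3}\le\varrho^3$. By Proposition~\ref{prop:stab} and \eqref{prod}, equation \eqref{eqw} has a solution on $J$ with $\norm{w}_{\EE^3}\pl\varrho^3$. Its Lipschitz constant with respect to the datum is $\pl1$. Admissibility and \eqref{ustar} follow from Lemma~\ref{lem:block}, for each of these solutions.

On $[t_*/2,t_*]$ let $\tilde u(t)=\mathcal D(\cU+w)(\lambda^2t)$ and $y(t)=\tilde u(t)-\cU(t)=\mathcal D(w+\fu)(\lambda^2t)$. Then
\[
\partial_ty+\PP\dv(\tilde u\otimes y+y\otimes\cU+F)=\Delta y .
\]
The norm of $L^2L^\infty$ is scale invariant. So, by \eqref{ustar}, $\tilde u$ satisfies the bounds of Lemma~\ref{lem:smoothing} with $h=t_*$. So does $\cU$, whose $W^{3,\infty}$ norm is $\pl1$. Since $\mathcal D$ multiplies $L^2$ norms by $\lambda^{-1/2}$,
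\[
\norm{\Phi(w(t_*))}_{H^3}=\norm{y(t_*)}_{H^3}\pl t_*^{-3/2}\lambda^{-1/2}\varrho^{-3}=\varrho^4 .
\]
The same argument, applied to the difference of two solutions, shows that the Lipschitz constant of $\Phi$ is $\pl t_*^{-3/2}\lambda^{-1/2}=\varrho^7$. Thus $\Phi$ is a contraction of the ball of radius $\varrho^3$.
\end{proof}

The magnetic Floquet operator of this solution is $\cT_BA=(S_{u_*}(\lambda^2t_*,t_*)A)(\lambda\,\cdot)$.

\begin{lemma}\label{lem:floquet}
$\cT_B$ has an eigenvector in $Z_1$ with an eigenvalue $\mu$ such that $|\mu|>1$.
\end{lemma}
\begin{proof}
We work with fields of type one. Let $A_*=e_+K_{t_*}$ and $\phi(A)=\fm(S_{u_*}(T,t_*)A)$.

On $[T,\lambda^2t_*]$, estimate \eqref{ustar} gives $\mathfrak k\pl\varrho^3(\log\lambda)^{1/2}\pl\varrho^3$ in Lemma~\ref{lem:duhamel} ii), which we apply with $\ell=\lambda$. By the mean value theorem for the heat kernel,
\[
\norm{K_{\lambda^2t_*-T}*A-\fm(A)e_+K_{\lambda^2t_*}}_{Z_\lambda}\pl(\lambda^2t_*)^{-1/2}\norm{A}_{Z_{2\ell_0}} .
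\]
Also $\norm{A(\lambda\,\cdot)}_{Z_1}=\lambda^{-3}\norm{A}_{Z_\lambda}$. Together with \eqref{upper}, these facts give
\[
\lambda^3\,\cT_BA=\phi(A)A_*+\mathcal RA,\qquad\norm{\mathcal R}_{Z_1\to Z_1}\pl\varrho^3\cG .
\]
Comparing $u_*$ with $U$ by \eqref{diff}, and using Lemma~\ref{lem:mean}, we get $\norm{\phi}\pl1+\eps\cG\pl\eps\cG$.

We now compute $\phi(A_*)$. By \eqref{diff} and \eqref{ustar}, we may replace $u_*$ by the admissible field $U+\eps v$, with an error $\pl\varrho^3\cG$. By Lemma~\ref{lem:duhamel} ii),
\[
\norm{A_*-S_{U+\eps v}(t_*,0)e_+\delta_0}_{Z_1}\pl t_*^{1/2}=\varrho^6 .
\]
Finally, we apply \eqref{duh} twice and use \eqref{upper} for the three propagators in the remainder. The ratios of $g$ telescope, and
\[
\big|\fm(S_{U+\eps v}(T,0)e_+\delta_0)-\fm(S_U(T,0)e_+\delta_0)-\eps\alpha(v)\big|\pl\eps^2\cG .
\]
The second term is $\pl1$ by Lemma~\ref{lem:mean}, whose proof applies to measures. Hence $|\phi(A_*)-\eps\alpha(v)|\pl\varrho\,\eps\cG$. By Proposition~\ref{prop:alpha}, the number $\mu_0=\phi(A_*)$ satisfies $|\mu_0|\ge\eps\cG/R^4$.

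On the disc $|\xi-\mu_0|\le|\mu_0|/2$ consider the holomorphic function
\[
\xi\big(1-\phi((\xi-\mathcal R)^{-1}A_*)\big)=\xi-\mu_0-\phi\big(\mathcal R(\xi-\mathcal R)^{-1}A_*\big).
\]
The last term is at most $C\norm{\phi}\norm{\mathcal R}/|\mu_0|\pl\varrho|\mu_0|$. By Rouch\'e's theorem the function has a zero $\xi$ in the disc. Then $(\xi-\mathcal R)^{-1}A_*$ is an eigenvector of $\cT_B$, with eigenvalue $\mu=\lambda^{-3}\xi$, and
\[
|\mu|\ge\tfrac12R^{-4}\lambda^{-3}\eps\cG=\tfrac12R^{-4}\varrho^{-8}>1 .\qedhere
\]
\end{proof}

We now fix $\tau$. In the rest of the proof, constants may depend on it.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathfrak a=\fu(0)$, and let $\fw$ be the local smooth Navier--Stokes solution with datum $\fw_0$.

\emph{Step 1: the maps between scales.} For large $N$, set on $J$
\[
\cU_N=\sum_{k=0}^{N-j_0}\fu_k+\lambda^{-N}\fw(\lambda^{-2N}t,\lambda^{-N}x).
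\]
Let $F_N$ be the sum of the tensor products of distinct summands. As in Lemma~\ref{lem:dss},
\begin{equation}\label{rate}
\norm{\cU_N-\cU}_{L^\infty W^{3,\infty}}+\norm{F_N-F}_{L^\infty H^3}\le C\lambda^{-N/2}.
\end{equation}
Let $\mathbb M=\{A:e^{2\langle x\rangle}A\in H^4\}$ and $\mathbb X=H^3_\sigma\times\mathbb M$. No symmetry is imposed from now on. The pair $(\cU_N+w,\curl A)$ solves \eqref{mhd} if
\begin{equation}\label{sys}
\begin{cases}
\partial_tw+\PP\dv(\cU_N\otimes w+w\otimes\cU_N+w\otimes w+F_N-\curl A\otimes\curl A)=\Delta w,\\
\partial_tA=\eta\Delta A+(\cU_N+w)\times\curl A .
\end{cases}
\end{equation}
Define
\[
\Phi_N:\ (w,A)(t_*)\longmapsto\big(\mathcal D(w+\fu)(\lambda^2t_*),\ A(\lambda^2t_*,\lambda\,\cdot)\big),
\]
and define $\Phi_\infty$ in the same way with $\cU,F$. Then $(w_*,0)$ is a fixed point of $\Phi_\infty$.

The lower order terms of \eqref{sys} are polynomial in the unknowns and the coefficients, and they lose one derivative. We apply the implicit function theorem to the mild formulation in $C(J;\mathbb X)$. By \eqref{rate}, for large $N$ the maps $\Phi_N$ are smooth on a fixed ball around $(w_*,0)$, where $\norm{\Phi_N-\Phi_\infty}_{C^1}\le C\lambda^{-N/2}$. The Lorentz force is quadratic, so the derivative of $\Phi_\infty$ at the fixed point is block diagonal, $\cT=\cT_u\oplus\cT_B$.

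\emph{Step 2: the spectrum of $\cT$.} The operator $\cT_B$ is compact on $\mathbb M$, because the evolution improves the regularity and the rescaling improves the weight. For the same reason, the eigenvector of Lemma~\ref{lem:floquet} belongs to the complexification of $\mathbb M$.

Let $\cT_0=\mathcal De^{(\lambda^2-1)t_*\Delta}$. Then $\cT_0^j=\mathcal D^je^{(\lambda^{2j}-1)t_*\Delta}$ has norm at most $C\lambda^{-j/2}$ on $H^3$. By Duhamel's formula, $\cT_u-\cT_0$ is bounded from $H^3$ to $H^{7/2}$. It is compact from $H^3$ to $L^2$, because $u_*(t,x)\to0$ as $|x|\to\infty$. So it is compact on $H^3$.

It follows that the spectrum of $\cT$ is discrete outside the disc of radius $\lambda^{-1/2}$. Choose $\varsigma\in(1,\min(|\mu|,\lambda^{1/4}))$ such that the circle of radius $\varsigma$ does not meet the spectrum. Let $\Pi$ be the spectral projection on its exterior. It is block diagonal, and its magnetic block is not zero.

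\emph{Step 3: backward orbits.} We look for sequences with $\Phi_N((w_*,0)+\mathsf x_N)=(w_*,0)+\mathsf x_{N-1}$ for $N>N_0$. This reads $\mathsf x_{N-1}=\cT\mathsf x_N+\mathcal H_N(\mathsf x_N)$. Here $\norm{\mathcal H_N(0)}_{\mathbb X}\le C\lambda^{-N/2}$, and the Lipschitz constant of $\mathcal H_N$ on the ball of radius $\delta$ is at most $C(\delta+\lambda^{-N/2})$. For $\mathsf y\in\Pi\mathbb X$ and $N\geq N_0$ consider
\[
\mathsf x_N=\cT^{N_0-N}\mathsf y-\sum_{j=N_0+1}^N\cT^{j-1-N}\Pi\,\mathcal H_j(\mathsf x_j)+\sum_{j>N}\cT^{j-1-N}(I-\Pi)\mathcal H_j(\mathsf x_j).
\]
Take $\delta$ small, then $N_0$ large and $\mathsf y$ small. The right-hand side is a contraction on the set of sequences with $\norm{\mathsf x_N}_{\mathbb X}\le\delta\varsigma^{N_0-N}$. Its fixed point is an orbit with $\Pi\mathsf x_{N_0}=\mathsf y$. We take $\mathsf y=(0,A^\sharp)$ with $A^\sharp\ne0$, which gives a continuum of choices.

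\emph{Step 4: the solutions.} Let $(w_N,A_N)$ solve \eqref{sys} with datum $(w_*,0)+\mathsf x_N$. For $t\in\lambda^{-2N}J$ and $N>N_0$ set
\[
u(t,x)=\lambda^N(\cU_N+w_N)(\lambda^{2N}t,\lambda^Nx),\qquad A(t,x)=A_N(\lambda^{2N}t,\lambda^Nx),\qquad B=\curl A .
\]
By the definition of $\Phi_N$, the pieces match. They form a solution of \eqref{mhd} in $C((0,T_0];H^3)$, with $T_0=\lambda^{-2N_0}t_*$. Such a solution is smooth and satisfies the energy equality between positive times.

By scaling, $\norm{u(t)}_{L^\infty}\le Ct^{-1/2}$, $\norm{B(t)}\le C\lambda^{-N/2}$ and $\norm{B(t)}_{L^3}\le C\varsigma^{-N}\le Ct^{\alpha_0}$, where $\alpha_0=\log\varsigma/(2\log\lambda)$. Moreover
\[
\Big\|u(t)-\fw(t)-\sum_{j=j_0}^N\lambda^j\fu(\lambda^{2j}t,\lambda^j\cdot)\Big\|\le C\lambda^{-N/2}.
\]
The $j$-th summand is continuous in $L^2$ and has norm at most $C\lambda^{-j/2}$. Hence $(u,B)(t)\to(u_0,0)$ in $L^2$ as $t\to0$, and the energy equality holds from time zero. After $T_0$ we continue with any Leray--Hopf solution.

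It remains to show that $B$ determines $A^\sharp$. Suppose that two of these orbits have the same $B$. The difference of their potentials solves the heat equation. So the $L^1$ norms $d_N$ of the differences of the $A_N(t_*)$ satisfy $d_{N-1}\le\lambda^{-3}d_N$. Since the $d_N$ are bounded, they vanish, and the two values of $A^\sharp$ coincide. The same argument shows that $B\equiv0$ on $(0,T_0]$ would force $A^\sharp=0$.

Finally, suppose that $B(t)=0$ for some $t\in(0,T_0]$. On compact subsets of $(0,T_0]$, the field $B$ solves a linear parabolic equation with bounded coefficients. Forward and backward uniqueness \cite{BT} give $B\equiv0$ on $(0,T_0]$, which we have just excluded.
\end{proof}

\appendix
\section{Proof of Lemma \ref{lem:spectral}}\label{app}
The growing mode is concentrated near the axis. It is a variant of the modes found asymptotically in \cite{Gilbert,RSS}.

Let $F_0=(\sO-q\sG)(1,|\xi|)$, $P=\xi\cdot\beta_*$ and $D=\dv\beta_*$. These two scalars have angular dependence $e^{i\theta}$ and solve the closed system
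\[
\partial_\sigma P=(\cA-\tfrac12-i\Gamma F_0)P-2\eta D,\qquad\partial_\sigma D=(\cA+\tfrac12-i\Gamma F_0)D-\frac{iq\Gamma}2e^{-|\xi|^2/4}P,
\]
with data $P=0$ and $D=e_+\cdot\nabla\delta_0$. Set $\xi=\Gamma^{-1/4}y$ and $\Xi=e^{|\xi|^2/8\eta}(P,\Gamma^{-1/2}D)$. Then $\partial_\sigma\Xi=(-i\Gamma F_0(0)+\Gamma^{1/2}H_\Gamma)\Xi$, where
\begin{gather*}
H_\Gamma=\eta\Delta-\frac{|y|^2}{16\eta\Gamma}+i\Psi_\Gamma(y)+\begin{pmatrix}0&-2\eta\\-\frac{iq}2e^{-|y|^2/(4\sqrt\Gamma)}&\Gamma^{-1/2}\end{pmatrix},\\
\Psi_\Gamma(y)=\Gamma^{1/2}\big(F_0(0)-F_0(\Gamma^{-1/4}y)\big).
\end{gather*}
As a function of $\rho=|\xi|^2/4$, the profile $F_0$ satisfies
\[
-\partial_\rho F_0=\int_0^1s'e^{-s'\rho}ds'-qe^{-\rho}\ge\Big(\frac12-q\Big)e^{-\rho},
\]
with equality at $\rho=0$. Fix $q\in(0,\frac12)$ and let $\omega=\frac14(\frac12-q)$. Then $\Psi_\Gamma\ge c\min(|y|^2,\Gamma^{1/2})$, and $\Psi_\Gamma\to\omega|y|^2$ locally uniformly as $\Gamma\to\infty$.

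Let $H_\Gamma^t$ be the operator with the transposed matrix. We let it act on the functions in $L^2(\R^2;\C^2)$ with angular dependence $e^{-i\theta}$. Its formal limit is
\[
H_\infty^t=\eta\Delta+i\omega|y|^2+\begin{pmatrix}0&-iq/2\\-2\eta&0\end{pmatrix},
\]
which has compact resolvent. We claim that the convergence holds in the norm resolvent sense. For a large fixed $\Lambda$, the real and imaginary parts of $\langle(\Lambda-H_\Gamma^t)\psi,\psi\rangle$ give
\[
\norm{\psi}_{H^1}^2+\int\min(|y|^2,\Gamma^{1/2})|\psi|^2\le C\norm{(\Lambda-H_\Gamma^t)\psi}^2 .
\]
So, if $f_\Gamma\rightharpoonup f$ weakly as $\Gamma\to\infty$, the functions $(\Lambda-H_\Gamma^t)^{-1}f_\Gamma$ are precompact in $L^2$. Every limit belongs to the form domain of $H^t_\infty$ and solves the limit equation, so it equals $(\Lambda-H^t_\infty)^{-1}f$. This proves the claim.

The operator $H_\infty^t$ is a complex harmonic oscillator plus a constant matrix. Its eigenvalues are simple, and they are
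\[
\pm\sqrt{i\eta q}-4(1+j)\sqrt{-i\eta\omega},\qquad j\ge0 .
\]
Let $\mu_\infty$ be the one with the plus sign and $j=0$, so that
\[
\operatorname{Re}\mu_\infty=\sqrt{\eta q/2}-4\sqrt{\eta\omega/2}.
\]
Its eigenfunction is $(y_1-iy_2)\exp(-\frac12\sqrt{-i\omega/\eta}\,|y|^2)$ times a constant vector, whose two components are nonzero. For large $\Gamma$, the operator $H_\Gamma^t$ therefore has an eigenvalue $\mu_\Gamma\to\mu_\infty$. The corresponding eigenfunctions $\psi^\Gamma$ converge in $L^2$, and in $C^1_{\rm loc}$ by elliptic regularity. In particular $e_+\cdot\nabla\psi_2^\Gamma(0)\ne0$, which means that $\psi^\Gamma$ has nonzero pairing with the initial datum of $\Xi$. Hence
\[
\Big|\int\Xi(\sigma)\cdot\psi^\Gamma\,dy\Big|=ce^{\gamma_*\sigma},\qquad\gamma_*=\Gamma^{1/2}\operatorname{Re}\mu_\Gamma,\quad c>0 .
\]
The norm $\norm{\Xi(\sigma+1)}$ is controlled by the form norm of $\beta_*(\sigma+1)$, and thus by $C\norm{\beta_*(\sigma)}_Y$. This gives the lower bound on $\beta_*$.

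Finally, $\gamma_*/\gamma\to2\operatorname{Re}\mu_\infty/\sqrt\eta$ as $\Gamma\to\infty$, and this limit tends to $1$ as $q\uparrow\frac12$. It suffices to choose $q$ close to $\frac12$ and then $\Gamma$ large. \qed

\end{document}
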